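# Asymptotic stability and modified scattering for moving kinks without flatness or symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kopylova and Komech proved asymptotic stability of moving kinks that have no internal mode and no threshold resonance. They assumed that the potential is quadratic up to an error of order 14 at both vacua, with equal masses. We remove the flatness assumption entirely and allow different masses. For small perturbations in a weighted Sobolev space we prove convergence to a uniformly moving kink, sharp $t^{-1/2}$ decay, and modified scattering in the uniform and global energy norms. The theorem applies to the $\phi^6$ kink.

## 1. Introduction

Consider
$$\phi_{tt}-\phi_{xx}+W'(\phi)=0,\qquad x\in\mathbb R,\tag{1.1}$$
where $W$ is smooth and
$$W(\zeta_\pm)=W'(\zeta_\pm)=0,\qquad W''(\zeta_\pm)=m_\pm^2>0,\qquad W>0\text{ on }(\zeta_-,\zeta_+).\tag{W}$$
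Let $H$ be the increasing static kink from $\zeta_-$ to $\zeta_+$, and let $L=-\partial_x^2+W''(H)$. Then $L\ge0$ and $LH'=0$. We assume:

**(S)** For $0<\lambda\le\min m_\pm^2$, the equation $Lf=\lambda f$ has no nonzero bounded solution.

For $m_+=m_-$ this is condition U2 of [KK].

### Previous results

* Kopylova and Komech [KK] assume (S) and $W(\phi)=\frac{m^2}2(\phi-\zeta_\pm)^2+O(|\phi-\zeta_\pm|^{14})$. They prove that a perturbed moving kink tends, in the energy norm, to a moving kink plus a free wave.
* Germain and Pusateri [GP] obtain sharp decay and modified scattering without flatness. Their application to kinks requires odd perturbations, so the kink does not move and the masses are equal. Chen, Diebou, Kairzhan and Pusateri [CDKP] allow an internal mode, for odd perturbations and a quartic far-field nonlinearity.
* Kowalczyk, Martel, Muñoz and Van Den Bosch [KMMV] treat energy-space perturbations of moving kinks under a repulsivity condition that covers $\phi^6$. Chen, Li and Yang [CLY] extend this to one internal mode. These results give convergence on bounded intervals around the kink, without rates or a description of the radiation.
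* For sine-Gordon, decay and asymptotics without symmetry are proved in [CLL, KY, CL], using integrability or special null structures.

Chen and Lührmann [CL, §1.2] note that [KK] is the only full asymptotic stability result outside symmetry for a general class of models. They expect such a result to hold for fairly general potentials with no internal mode and no resonance. I know of no earlier proof of this, and of no earlier global asymptotics near a kink with $m_+\ne m_-$.

### Results

In the cone $t>|x|$ write $t=\rho\cosh y$ and $x=\rho\sinh y$. Put $\gamma_v=(1-v^2)^{-1/2}$ and
$$\kappa_\pm=\frac{3W''W''''-5(W''')^2}{48\,m_\pm^3}\Big|_{\zeta_\pm}.$$

**Theorem 1.** Assume (W) and (S). Let $|v_0|<1$, $\phi_0=H(\gamma_{v_0}(x-v_0t))$ and $c=1/5000$. There are $\epsilon_0,C>0$ with the following property. Suppose $(\phi,\phi_t)=(\phi_0,\partial_t\phi_0)+(u_0,u_1)$ at $t=0$, with
$$\epsilon:=\|\langle x\rangle^6u_0\|_{H^5}+\|\langle x\rangle^6u_1\|_{H^4}\le\epsilon_0 .$$
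Then the solution of (1.1) is global. There are constants $v_+=\tanh y_+$ and $x_+$, a $C^1$ path $q$, and a continuous $A:\mathbb R\to\mathbb C$ with $A(y_+)=0$, such that for $t\ge1$
$$|v_+-v_0|+|x_+|+e^{3|y|/4}|A(y)|\le C\epsilon,\qquad |q(t)-v_+t-x_+|+t|\dot q(t)-v_+|\le C\epsilon^2t^{-c}.$$
Define $\phi_+=H(\gamma_{v_+}(x-v_+t-x_+))$. Set $\Psi=0$ for $|x|\ge t$, and otherwise
$$\Psi=\rho^{-1/2}A(y)\,e^{i(m\rho+\kappa|A(y)|^2\log\rho)},\tag{1.2}$$
where $(m,\kappa)=(m_\pm,\kappa_\pm)$ for $\pm(y-y_+)>0$. Then for $t\ge 1$:

**(a)** $\|\phi-H(\gamma_{v_+}(x-q(t)))-\operatorname{Re}\Psi\|_{L^\infty_x}\le C\epsilon t^{-1/2-c}$, and $\|\Psi\|_{L^\infty_x}\le C\epsilon t^{-1/2}$.

**(b)** $\big\|(1,\partial_t,\partial_x)(\phi-\phi_+)-\operatorname{Re}\big[(1,im\cosh y,-im\sinh y)\Psi\big]\big\|_{L^2_x}\le C\epsilon t^{-c}$.

**(c)** $A\equiv0$ only if $\phi\equiv\phi_+$. Thus the rate $t^{-1/2}$ is attained by every such solution that is not a kink.

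**Corollary 2.** Suppose also that $m_+=m_-$. Then $\phi-\phi_+$ is asymptotic in $H^1\times L^2$ to a free Klein–Gordon wave if and only if $\kappa A\equiv0$. In particular, free scattering holds when the exponent 14 of [KK] is replaced by 5. It fails for every non-kink solution in Theorem 1 when $\kappa_+\kappa_-\neq0$.

**Corollary 3.** Theorem 1 applies to the $\phi^6$ model $W=\frac12\phi^2(1-\phi^2)^2$, with $(\zeta_-,\zeta_+)=(0,1)$, $(m_-,m_+)=(1,2)$ and $(\kappa_-,\kappa_+)=(-\frac32,-12)$. It also applies to every smooth potential that satisfies the criterion of [KMMV, Theorem 2].

Compared with [KK], our data are smoother and more localized, and the rate in (b) is $t^{-c}$ rather than $t^{-1/2}$. The $\phi^4$ and sine-Gordon kinks violate (S) and are not covered.

### Method

On each side of the kink, the perturbation solves a constant-coefficient equation with a localized source. We study it on hyperboloids with Shatah's normal form, following [Kl, Sh, D, LS, St]. The exterior estimate uses weights in the spirit of [KWY].

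The main new step is Proposition 6(ii). It shows that the waves which the nonlinearity sends back to the kink decay locally as fast as the source, after an odd reflection. This closes the estimates with only slightly more than half a derivative in $y$, which is little enough to tolerate the second threshold $\max m_\pm$. The final velocity is then found by a shooting argument.

## 2. Notation and two preliminary estimates

Rescale so that $\min m_\pm=1$. Then $H-\zeta_\pm$ and its derivatives are $O(e^{-|x|})$ for $\pm x\ge0$. Modify $W$ outside $[\zeta_--1,\zeta_++1]$ so that $W'\in C_c^\infty$. The solution is then global and keeps its weighted regularity on finite time intervals. Our bounds will show that it never reaches the modified region.

Fix
$$\mu=10^{-3},\qquad\sigma=\tfrac12+\mu,\qquad\delta=\mu/100,\qquad\theta=\tfrac1{50},\qquad\nu=\tfrac14 .$$
Write $\Box=\partial_t^2-\partial_x^2$ and
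$$D_T=[0,T]\times\mathbb R,\qquad\mathcal I=\{t>|x|,\ \rho\ge2\},\qquad\mathcal O=\{t\ge0,\ t^2-x^2\le4\}.$$
Let $\partial^{\le j}$ denote all $(t,x)$-derivatives of order at most $j$. Define
$$\|u\|_{LE^j(D)}=\|\langle t\rangle^\sigma e^{-\nu|x|}\partial^{\le j}u\|_{L^2(D)},\qquad\|F\|_{Y(D)}=\|\langle t\rangle^\sigma e^{\nu|x|}\partial^{\le1}F\|_{L^2(D)},$$
$$[u]=\|e^{3|y|/4}(\partial_y^{\le2}u,\ \partial_y^{\le1}\partial_\rho u)\|_{L^2_y}\quad\text{at }\rho=2.$$
Finally, let $\Gamma_0=t\partial_x+x\partial_t$, $\Gamma=(\partial_t,\partial_x,\Gamma_0)$ and $\langle t,x\rangle=1+|t|+|x|$.

**Lemma 4 (exterior region).** On $\{|x|\ge|t|-2\}$,
$$|\Gamma^{\le4}(\phi-\phi_0)|+\langle t,x\rangle|\Gamma^{\le2}(\phi-\phi_0)|\lesssim\epsilon .$$

*Proof.* By time reversal take $t\ge0$. Let $u=\phi-\phi_0$ and $l=3+|x|-t\ge1$. Let $m(x)>0$ be smooth and equal to $m_\pm$ for $\pm x\ge1$. Put
$$\mathcal E(t)=\sum_{v=\Gamma^Iu,\ |I|\le4}\ \int_{|x|\ge t-2}l^3\,(v_t^2+v_x^2+m^2v^2)\,dx .$$
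Then $\mathcal E(0)\lesssim\epsilon^2$, and Sobolev's inequality gives $|\Gamma^{\le4}u|\lesssim l^{-3/2}\mathcal E^{1/2}$.

In this region $\phi_0$ approaches the vacua exponentially in $\langle t,x\rangle$, together with its derivatives. So, while $\mathcal E$ is small,
$$|(\Box+m^2)\Gamma^Iu|\lesssim\big(e^{-c'\langle t,x\rangle}+|\Gamma^{\le2}u|\big)\,|\Gamma^{\le|I|}u|,\qquad|I|\le4.\tag{2.1}$$
The identity $(t+x)(\partial_t+\partial_x)=2\Gamma_0+(t-x)(\partial_t-\partial_x)$ gives $|\Box v|\lesssim l\langle t,x\rangle^{-1}|\Gamma^{\le2}v|$. Solving (2.1) for the mass term when $|I|\le2$, we obtain
$$|\Gamma^{\le2}u|\lesssim l^{-1/2}\langle t,x\rangle^{-1}\mathcal E^{1/2}.$$
In the energy identity the boundary terms and the derivative of $l^3$ have a favorable sign. With $\mathcal G=\int l^2|\Gamma^{\le4}u|^2dx$ over the same region,
$$\mathcal E'+c'\mathcal G\le Ce^{-c't}\mathcal E+C(1+t)^{-1}\mathcal E\,\mathcal G^{1/2}.$$
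Hence $\mathcal E'\lesssim e^{-c't}\mathcal E+(1+t)^{-2}\mathcal E^2$, and $\mathcal E\lesssim\epsilon^2$ by continuity. ∎

Let $P_c$ be the orthogonal projection onto $\{H'\}^\perp$.

**Lemma 5 (local decay).** If $(\partial_t^2+L)r=F$ on $D_T$ and $r=0$ near $t=0$, then $\|P_cr\|_{LE^2(D_T)}\lesssim\|F\|_{Y(D_T)}$, uniformly in $T$.

*Proof.* For $0\le\operatorname{Im}\tau\le1$ let $k_\pm=(\tau^2-m_\pm^2)^{1/2}$ be the continuous branch with $\operatorname{Im}k_\pm\ge0$. Put
$$\mathfrak d(\tau)=1+\sum_\pm|k_\pm|^{-1},\qquad\psi(x)=x\operatorname{Im}k_{\operatorname{sgn}x}.$$
Let $f_\pm\sim e^{\pm ik_\pm x}$ at $\pm\infty$ be the Jost solutions of $Lf=\tau^2f$. Construct each by the usual Volterra iteration on its own half-line (cf. [DT]), and continue it from $x=0$ by the Volterra equation on the other half-line. The potential converges exponentially and $|dk_\pm/d\tau|\lesssim\mathfrak d$. Hence, for $j,n\in\{0,1\}$,
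$$|\partial_x^j\partial_\tau^nf_\pm|\lesssim\langle\tau\rangle^j\mathfrak d^n\langle x\rangle^3e^{\mp\psi(x)},\qquad\mathcal W:=f_+f_-'-f_+'f_-=-2i\tau+O(1).$$

The Wronskian $\mathcal W$ vanishes only at $\tau=0$. For $\operatorname{Im}\tau>0$ this follows from $L\ge0$, and for real $0<|\tau|\le1$ it follows from (S). Suppose that $\tau$ is real, $|\tau|>1$ and $f_+=zf_-$. Constancy of $\operatorname{Im}(\bar f_+f_+')$ gives $\operatorname{Re}k_+=-|z|^2\operatorname{Re}k_-$. This is impossible, since $\tau\operatorname{Re}k_\pm\ge0$ and they are not both zero.

The resolvent kernel is $f_+(\max(x,x'))f_-(\min(x,x'))/\mathcal W$, and $\psi$ is nondecreasing. Therefore
$$M(\tau)=e^{-\nu|x|}(1,\tau,\partial_x)(L-\tau^2)^{-1}P_c\,e^{-\nu|x|}$$
satisfies $\|M\|\lesssim1$ and $\|M'\|\lesssim\mathfrak d$ on $L^2$. For $|\tau|\le\frac12$ these bounds come from the spectral gap instead.

We have $\mathfrak d\in L^\infty+L^{4/3}$ uniformly on horizontal lines. By Young's inequality, $\|M(\cdot+s)-M\|$ is at most $C|s|$ plus a function of $L^2$ norm $O(|s|^{3/4})$. Since $\frac12<\sigma<\frac34$, the difference characterization of $H^\sigma$ and the embedding $H^\sigma\subset L^\infty$ show that $M$ is a multiplier on $H^\sigma(\mathbb R;L^2)$, uniformly in $\operatorname{Im}\tau$.

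Extend $F$ by zero, take the Fourier–Laplace transform, and let $\operatorname{Im}\tau\downarrow0$. This gives
$$\|P_cr\|_{LE^1}\lesssim\|\langle t\rangle^\sigma e^{\nu|x|}F\|_{L^2}.$$
Apply this also to $r_t$, and recover $\partial_x^2P_cr$ from the equation. ∎

## 3. The constant-coefficient equation

**Proposition 6.** Let $m\ge1$, and let $N\in C_c^\infty(\mathbb R)$ be real with $N(s)=\alpha s^2+\beta s^3+O(s^4)$. Let $u$ be the real solution of
$$(\Box+m^2)u+N(u)=F\ \text{ in }\mathcal I,\qquad[u]+\|F\|_{Y(\mathcal I)}\le\eta,$$
where $\eta$ is sufficiently small.

**(i)** There is a continuous $A$ with $|A|\lesssim\eta e^{-3|y|/4}$ such that
$$|(u,u_\rho,\rho^{-1}u_y)-\operatorname{Re}(\Psi,im\Psi,0)|\lesssim\eta\rho^{-1/2-\mu/5}e^{-3|y|/4}.$$
Here $\Psi$ is given by (1.2) with $\kappa=\frac{3\beta}{8m}-\frac{5\alpha^2}{12m^3}$.

**(ii)** Suppose also that $u=0$ for $|x|\le1$, $t\le T$. If $z$ is real and $(\Box+m^2)z=-N(u)$ in $\mathcal I$, then, uniformly in $T$,
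$$\|\partial_xz\|_{LE^1(\mathcal I\cap D_T)}\lesssim[z]+\eta^2.$$

We prove (i) in this section and (ii) in the next. Rescale to $m=1$. The initial hyperboloid becomes $\rho=\rho_0\ge2$, and $\nu$ becomes another positive constant.

### 3.1 Setup

Let $h=1/\rho$ and $d=h\partial_y$. Let $k$ be the frequency dual to $y$, and put $\xi=hk$ and $\omega=\langle\xi\rangle$. We identify symbols with Fourier multipliers. For a pair $X=(X_0,X_1)$ write $\mathbf X=(X_0,dX_0,X_1)$.

With $w=\rho^{1/2}u$, $p=w_\rho$ and $U=(w,p)$, the equation becomes
$$\partial_\rho U=\mathcal AU+(0,f+n),\qquad\mathcal AX=\big(X_1,-(\omega^2+h^2/4)X_0\big),$$
where $f=\rho^{1/2}F$ and $n=-\rho^{1/2}N(h^{1/2}w)$.

Let $P_K$, $K=1,2,4,\dots$, be inhomogeneous Littlewood–Paley projections in $y$. The *blocks* are the intervals $I_S=[S,2S]$ with $S=\rho_0,2\rho_0,4\rho_0,\dots$. Let $\Omega$ range over the weights $e^{by}$, $b\in\{0,\pm\frac34\}$. Define
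$$\|g\|_B=\sup_KK^\sigma\|P_Kg\|_2,\qquad\|g\|_{B*}=\max_\Omega\|\Omega g\|_B,\qquad\|g\|_{\infty*}=\max_\Omega\|\Omega g\|_\infty .$$
We use the embedding $B\subset C^\mu$ and the product bound $\|g_1g_2\|_B\lesssim\|g_1\|_B\|g_2\|_\infty+\|g_1\|_\infty\|g_2\|_B$. Since $N$ is globally Lipschitz, the solution is global and $\Omega\mathbf U\in C_\rho H^1_y$.

We have $d=\sinh y\,\partial_t+\cosh y\,\partial_x$, $\cosh y\le\langle x\rangle$ and $dt\,dx=\rho\,d\rho\,dy$. So
$$\varphi(\rho):=\rho^\sigma\|e^{\nu|x|/2}d^{\le1}f\|_2\quad\text{satisfies}\quad\|\varphi\|_{L^2}\lesssim\eta.$$
Since $|x|\ge\rho|y|$, Cauchy–Schwarz and interpolation give
$$\begin{gathered}\|\Omega f\|_1\lesssim\rho^{-\frac12-\sigma}\varphi,\qquad\|\Omega f\|_\infty\lesssim\rho^{-\mu}\varphi,\qquad\|\Omega f\|_B\lesssim\varphi,\\ \|d^{\le1}(\Omega f)\|_{L^1_yL^2_\rho(I_S)}\lesssim\eta S^{-\frac12-\sigma}.\end{gathered}\tag{3.1}$$

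### 3.2 The linear flow

Put $\lambda_\pm=\pm i\omega+\omega_\rho/(2\omega)$ and $X^\pm=X_1+\lambda_\pm X_0$. Note that $\omega_\rho/\omega=-h\xi^2/\omega^2$. We can write
$$X^\pm=\ell^\pm\mathbf X,\qquad\mathbf X=\mathbf r^+X^++\mathbf r^-X^-,$$
where $\ell^\pm$, $\mathbf r^\pm$ and their $\rho\partial_\rho$-derivatives are symbols of order zero in $\xi$. If $\partial_\rho X=\mathcal AX+\mathcal F$, direct computation gives
$$\partial_\rho X^\pm=\lambda_\pm X^\pm+\mathcal F^\pm+h^2e(\xi)X_0,\tag{3.2}$$
with $e$ of order zero. The propagator of $\lambda_+$ is
$$E(\rho,s)=\big(\omega(\rho)/\omega(s)\big)^{1/2}e^{i\Phi},\qquad\Phi(k)=\int_s^\rho\omega .$$
It is a contraction on $L^2$ for $\rho\ge s$.

A *$K$-symbol* is a function $M(\rho,k)$ supported in $K/8\le k\le8K$ with $|\partial_k^jM|\lesssim_jK^{-j}$. Put
$$c_{K,S}=\min\big(KS,\ S^2\langle K/S\rangle/K\big)^{1/2}\ge S^{1/2}.$$

**Lemma 7.** Let $M$ be a $K$-symbol.

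(a) For $\rho\ge s$, the convolution kernel of $ME(\rho,s)$ is $O_j(K\langle Ky\rangle^{-j})$ for every $j$, provided $y\ge0$ or $|y|\ge16K/s$.

(b) For $s,\rho\in I_S$,
$$\sup_y\|ME(\cdot,s)g\|_{L^2(I_S)}\lesssim c_{K,S}\|g\|_2,\qquad\Big\|\int_S^\rho E(\rho,s)Mg(s)\,ds\Big\|_2\lesssim c_{K,S}\|g\|_{L^1_yL^2_s}.$$

(c) The last integral is also $O\big((S+K)^{3/4}\|g\|_{L^2_sL^1_y}\big)$ in $L^2$.

*Proof.* On the support of $M$, for $\rho\ge s$, we have $0\le\Phi'\le8K/s$, $\Phi'(k)\approx\Phi'(K)$ and $|\Phi^{(j)}|\lesssim K^{1-j}\Phi'$ for $j\ge1$. In the regions of (a), integration by parts therefore bounds the kernel by $K(1+K|y|+K\Phi'(K))^{-j}$.

On a block, $|\Phi'|\approx|\rho-s|K/(S^2\langle K/S\rangle)$. The kernel bound at $y=0$, the $TT^*$ argument and Schur's test give (b).

On a block we also have $|\Phi''|\approx|\rho-s|S^{-2}\langle K/S\rangle^{-3}$. By van der Corput's lemma the kernel is $O(S\langle K/S\rangle^{3/2}|\rho-s|^{-1/2})$. Then $TT^*$ and Schur's test give (c). ∎

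By conjugation and reflection, (b) also holds for $\lambda_-$ and for negative frequencies. It holds for $P_1$ by Bernstein's inequality.

### 3.3 The normal form

Let $\Delta=3+4(\xi_1^2+\xi_1\xi_2+\xi_2^2)$. We write $Q$ for any finite sum of bilinear multipliers, applied to components of the arguments, with symbols $\mathsf q(hk_1,hk_2)$. Here $\mathsf q=\mathsf p/\Delta^j$ and $\mathsf p$ is a polynomial of degree at most $2j-1$. These are symbols of order $-1$, so a dyadic decomposition gives the following facts.

* We have $Q(g_1,g_2)(y)=\int g_1(y-hz_1)g_2(y-hz_2)\check{\mathsf q}(z)\,dz$, and all moments of $|\check{\mathsf q}|$ are finite.
* In $P_KQ$ with $K\ge\rho$, only the part $|\xi_1|+|\xi_2|\gtrsim K/\rho$ of the symbol matters. Its kernel has moments $O(\rho/K)$.
* Moving $\Omega$ onto the first argument replaces $\xi_1$ by $\xi_1+ibh$. Both facts persist, because $|bh|\le\frac38$ keeps $\Delta$ elliptic.

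Define $|||g|||=\sup_{K,\Omega}K^\sigma\langle K/\rho\rangle\|P_K\Omega g\|_2$. It follows that
$$|||Q(g_1,g_2)|||\lesssim\|g_1\|_{B*}\|g_2\|_\infty+\|g_1\|_{\infty*}\|g_2\|_B.\tag{3.3}$$

Let $G$ have symbol $1/\Delta$, and set
$$\mathcal B_0=G(w,w)+2G(dw,dw)+2G(p,p),\qquad\mathcal B_1=-2G(w,p)+4\,dG(dw,p).$$
Then $\boldsymbol{\mathcal B}=Q(\mathbf U,\mathbf U)$. With $h$ frozen, the flow $\dot w=p$, $\dot p=-\omega^2w$ gives
$$\dot{\mathcal B}_0=\mathcal B_1,\qquad\dot{\mathcal B}_1+\omega^2\mathcal B_0=w^2.$$
The second identity reduces to $4\langle\xi_1\rangle^2\langle\xi_2\rangle^2-(2\xi_1\xi_2-1)^2=\Delta$. Hence $V=U+\alpha h^{1/2}\mathcal B$ solves
$$\partial_\rho V=\mathcal AV+(0,f)+\mathcal N,\tag{3.4}$$
where
$$\mathcal N=(0,n+\alpha h^{1/2}w^2)+\alpha h^{1/2}\big(4G(p,n+f),\ -2G(w,n+f)+4dG(dw,n+f)\big)+\mathcal N'.$$
The term $\mathcal N'$ comes from differentiating $h$ and from $h^2/4$. It satisfies $\boldsymbol{\mathcal N}'=h^{3/2}Q(\mathbf U,\mathbf U)+h^{5/2}Q(\mathbf U,\mathbf U)$. Expanding $n$, we get
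$$\boldsymbol{\mathcal N}=h\mathbf T(\mathbf U,\mathbf U,\mathbf U)+h^{1/2}Q(\mathbf U,f)+\mathbf R.$$
The symmetric trilinear form $\mathbf T$ is a combination of $w^3$ and $Q(\mathbf U,w^2)$. Every term of $\mathbf R$ carries at least $h^{3/2}$.

Let $\eta_1=C_0\eta$ with $\eta_1^2\le\eta$, and make the bootstrap assumption
$$\|\mathbf U\|_{\infty*}+\rho^{-\delta}\|\mathbf U\|_{B*}\le\eta_1.\tag{3.5}$$
Then (3.1) and (3.3) give
$$\begin{gathered}|||\boldsymbol{\mathcal B}|||\lesssim\eta_1^2\rho^\delta,\qquad|||\mathbf T|||\lesssim\eta_1^3\rho^\delta,\\ |||Q(\mathbf U,f)|||\lesssim\eta_1\varphi,\qquad|||\mathbf R|||\lesssim\eta_1^2\rho^{-3/2+\delta}.\end{gathered}\tag{3.6}$$
For the terms that are functions of $w$ alone, the factor $\langle K/\rho\rangle$ is obtained by applying $d$, since $dw$ is a component of $\mathbf U$. In particular,
$$\|P_K\Omega\boldsymbol{\mathcal N}\|_{L^2(I_S)L^2}\lesssim\eta_1^2S^{-1/2+\delta}\langle K/S\rangle^{-1}K^{-\sigma}.\tag{3.7}$$

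### 3.4 Proof of Proposition 6(i)

**The Besov bound.** For $X=\Omega V$, the symbol $\xi$ in $\mathcal A$ becomes $\xi+ibh$. Thus (3.2) becomes
$$\partial_\rho X^\pm=\lambda_\pm X^\pm-bh\tfrac\xi\omega(X^+-X^-)+O(h^2)X_0+\Omega f+(\Omega\mathcal N)^\pm .$$
For the homogeneous system at a fixed frequency, the logarithmic derivative of $(|X^+|^2+|X^-|^2)^{1/2}$ is at most
$$\frac{\omega_\rho}{2\omega}+\frac34\,\frac{h|\xi|}\omega+Ch^2 .$$
Since $\int_s^\rho h|\xi|/\omega\le\log(2\omega(s)/\omega(\rho))$, the propagator from time $s$ has norm $O(\omega(s)^{1/4})$.

On one block the $O(h)$ terms are handled by Gronwall's inequality. By Lemma 7(b) and (3.1), the response on $I_S$ to the source $1_{I_S}P_K\Omega f$ is bounded in $L^2$ by
$$C\eta\,c_{K,S}\langle K/S\rangle^{-1}S^{-\frac12-\sigma}\lesssim\eta K^{-\sigma}\min\big((K/S)^\mu,(S/K)^{1-\sigma}\big).\tag{3.8}$$
This remains summable in $S$ after multiplication by $\langle K/S\rangle^{1/4}$. The data are $O(\eta)$ in $H^1$, and $\sigma+\frac14<1$. Adding (3.7) and using (3.6), we get
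$$\|\mathbf V\|_{B*}+\|\mathbf U\|_{B*}\lesssim\eta\rho^\delta,\tag{3.9}$$
with a constant independent of $C_0$.

**The pointwise bound.** Let $J$ be convolution with a smooth compactly supported bump of integral one and width $\rho^{-1/4}$. Then
$$\|(1-J)g\|_{\infty*}+\rho\|(\partial_\rho J)g\|_{\infty*}\lesssim\rho^{-\mu/4}\|g\|_{B*},\qquad\|d^jJg\|_{\infty*}\lesssim\rho^{-3j/4}\|g\|_{\infty*}.$$
Hence $A_0=e^{-i\rho}J(V_1+iV_0)$ satisfies
$$\|p+iw-e^{i\rho}A_0\|_{\infty*}+\|dw\|_{\infty*}\lesssim\eta\rho^{-\mu/5}.\tag{3.10}$$

By the kernel representation and Hölder continuity, replacing the symbols in $\mathbf T$ by their values at zero costs $O(\eta\rho^{\delta-\mu})$ in $\|\cdot\|_{\infty*}$. The cubic part of $\mathcal N_1+i\mathcal N_0$ then becomes
$$h\big[(\tfrac23\alpha^2-\beta)w^3-\tfrac{4i}3\alpha^2pw^2\big].$$
Substitute (3.10). With $\kappa=\frac38\beta-\frac5{12}\alpha^2$ and constants $c_1,c_2,c_3$, equation (3.4) gives
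$$\partial_\rho A_0=i\kappa h|A_0|^2A_0+h\big(c_1e^{2i\rho}A_0^3+c_2e^{-2i\rho}|A_0|^2\bar A_0+c_3e^{-4i\rho}\bar A_0^3\big)+\mathrm{Err}.$$
By (3.1), (3.6) and the bounds on $J$,
$$\|\mathrm{Err}\|_{\infty*}\lesssim\eta\rho^{-1-\mu/5}+\rho^{-\sigma}\varphi .$$
The integral of the right side over $\rho\ge S$ is $O(\eta S^{-\mu/5})$.

Integrate the three oscillating terms by parts. This produces $A_1=A_0+O(h|A_0|^3)$ with $\partial_\rho A_1=i\kappa h|A_1|^2A_1+\mathrm{Err}$ and the same error bound. Since $\kappa$ is real, $\|A_1\|_{\infty*}\lesssim\eta$. Together with (3.9) and (3.10), this improves (3.5) when $C_0$ is large. So (3.5) holds for all $\rho$.

The same equation shows that $|A_1|$ converges to a limit $|A|$, and then that $A_1e^{-i\kappa|A|^2\log\rho}$ converges. Both limits hold in $\|\cdot\|_{\infty*}$ at rate $\eta\rho^{-\mu/5}$. Calling the second limit $iA$ and undoing the scaling proves (i). ∎

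## 4. Waves returning to the kink: proof of Proposition 6(ii)

Throughout this section $\rho\le T$, and all blocks are truncated at $T$. Since $\mathbf U(\rho,0)=0$, (3.9) gives
$$|\mathbf U(\rho,y)|\lesssim\eta\rho^\delta|y|^\mu.\tag{4.1}$$

Fix $K\ge2$. Let $\Pi$ be the positive-frequency half of $P_K$, supported in $[K/2,2K]$. Let $\tilde\Pi$ be a $K$-symbol equal to 1 on $[K/4,4K]$. By Lemma 7(a), the component $\Pi X^+$ moves to the left. The other three sign combinations follow from this one by complex conjugation and by $y\mapsto-y$.

Put $y_0=K^{-3/4}$ and $\Theta=\eta^2S^{3\delta}K^{-\sigma}$. We say that a function $g$ on $I_S\times\mathbb R$ has

* **type 1** if $\|g\|_{L^1L^2}\lesssim\Theta K^{-3\mu/2}$;
* **type 2** if its spectrum lies in $[K/4,4K]$, $\|g\|_{L^2L^2}\lesssim S^{-1/2}\Theta$, and $\sup_{\rho\in I_S}\|\int_S^\rho E(\rho,s)g\,ds\|_2\lesssim\Theta K^{-\theta}$;
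* **type 3** if $\|g\|_{L^1L^2}\lesssim\Theta$ and either $g$ is supported in $y\le-y_0$, or $S\ge K^{7/4}$ and $g$ is supported in $|y|\ge17y_0$.

Type 1 terms are small, type 2 terms oscillate, and type 3 terms do not reach $y=0$.

**Lemma 8.** On each block, $\Pi\mathcal N^+$ is a sum of functions of these three types.

*Proof.* If $K$ is bounded or $S\le K^{1-\theta}$, then (3.7) gives type 1. So let $K$ be large and $S>K^{1-\theta}$. Then $\mathbf R$ contributes type 1 by (3.6).

**Late blocks: $S\ge K^{7/4}$.** The term $h^{1/2}Q(\mathbf U,f)$ has $L^1L^2$ norm $O(\eta^2S^{-\sigma})$, so it contributes type 1.

In the cubic term split each factor at frequency $K/16$. At least one factor is high, and it has $L^2$ norm $O(\eta S^\delta K^{-\sigma})$. By (4.1), each of the other two is $O(\eta S^\delta(|y|+y_0)^\mu)$. All kernels have bounded moments at scale $1/K\le y_0$. Therefore
$$\|(|y|+y_0)^{-2\mu}\,\Pi\ell^+\mathbf T\|_2\lesssim\eta^3S^{3\delta}K^{-\sigma}.$$
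Since $y_0^{2\mu}=K^{-3\mu/2}$, the part of $h\Pi\ell^+\mathbf T$ in $|y|<17y_0$ has type 1. The rest has type 3.

**Middle blocks: $K^{1-\theta}<S<K^{7/4}$.**

*Step 1: reduction to one high-frequency factor.* The term $h^{1/2}Q(\mathbf U,f)$ has $L^2L^1$ norm $O(\eta^2S^{-1-\sigma})$. By Lemma 7(c) and (3.6), it contributes type 2.

Replacing $\mathbf U$ by $\mathbf V$ in $h\mathbf T$ produces type 1. Split each factor $\mathbf V$ at frequency $K'=K^{1-2\theta}$. The term with three low factors is annihilated by $\Pi$. Terms with at least two high factors have $L^2L^1$ norm $O(\eta^3S^{-1/2+2\delta}K'^{-2\sigma})$. They contribute type 2 by the product bound and Lemma 7(c), because
$$(S+K)^{3/4}S^{-1/2}K'^{-2\sigma}\lesssim K^{\frac7{16}-2\sigma(1-2\theta)}\le K^{-\sigma-\theta}.$$

In the remaining term the high factor may be replaced by $\tilde\Pi\mathbf V$. In the kernel representation of $\Pi\ell^+\mathbf T$, replace the two low factors by their values at the output point. The relative error is $O(K'(K^{-1}+h))=O(K^{-\theta})$, which gives type 1.

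Now substitute $\mathbf V=\mathbf r^+V^++\mathbf r^-V^-$. We are left with finitely many terms
$$g_\pm=h\,a\,M\,\Pi V^\pm .$$
Here $M$ is a $K$-symbol with $|\partial_\rho M|\lesssim h$, and $a$ is a product of two components of $\mathbf r^+P_{\le K'}V^+$ or $\mathbf r^-P_{\le K'}V^-$. Since $K'\le S$, these low-frequency multipliers have integrable kernels at scale $1/K'\le y_0$. So (3.5) and (4.1) give
$$|a|+|\partial_ya|/K'\lesssim\eta^2,\qquad|a|\lesssim\eta^2S^{2\delta}K^{-3\mu/2}\ \text{ for }|y|\le2y_0.\tag{4.2}$$

*Step 2: $g_-$ has type 2.* By (3.2), for some $j\in\{0,\pm2\}$,
$$\partial_\rho a=ija+a_1,\qquad\partial_\rho\Pi V^-=-i\omega\Pi V^-+e_1 .$$
By (3.1), (3.7) and Bernstein's inequality,
$$\|a_1\|_{L^1L^\infty}\lesssim\eta^2\big(K'^2/S+S^\delta+KS^{-1/2}\big),\qquad\|e_1\|_{L^1L^2}\lesssim\eta K^{-\sigma}\big(S^\delta+K^{1+\mu}S^{-1/2}\big).$$
Let $\Xi=(S+K)/K^2\lesssim K^{-1/4}$. On the support of $M$ we have $|j-2\omega|\ge2(\omega-1)\approx h/\Xi$. So $M_1=hM/(i(j-2\omega))$ satisfies $|M_1|+\rho|\partial_\rho M_1|\lesssim\Xi$, and
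$$(\partial_\rho-\lambda_+)(aM_1\Pi V^-)=g_-+a_1M_1\Pi V^-+aM_1e_1-i[\omega,a]M_1\Pi V^-+O_{L^2}(h\Xi\Theta).$$
In the commutator we may replace $\omega$ by $(\omega-1)\tilde\Pi$, which is $h/\Xi$ times a $K$-symbol. By (4.2), this term is $O_{L^2}(h\Theta K'/K)$. Moreover,
$$\Xi K'^2/S\lesssim K^{-3\theta},\qquad\Xi K^{1+\mu}S^{-1/2}\lesssim K^{-1/8+\mu}.$$
Thus every term on the right other than $g_-$ is $O(\Theta K^{-\theta})$ in $L^1L^2$. Also $\|aM_1\Pi V^-\|_2\lesssim\Xi\Theta$. Integrating the identity against $E(\rho,s)$ shows that $g_-$ has type 2.

*Step 3: the terms $g_+$.* The part in $y\le-y_0$ has type 3. Let $\mathcal D(\rho)=\|\Pi V^+\|_{L^2(y>y_0)}$. Use (4.2) on $|y|\le2y_0$, and the rapid decay of the kernel of $M$ for $y>2y_0$. This gives
$$\|g_+\|_{L^2(y>-y_0)}\lesssim h\eta^2\big(\mathcal D(\rho)+\eta\rho^{3\delta}K^{-\sigma-3\mu/2}\big).\tag{4.3}$$

We estimate $\mathcal D$ on the middle blocks by Duhamel's formula for (3.2), with propagator $E\tilde\Pi$.

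* The data and the $h^2$ term contribute $O(\eta K^{-1})$.
* Types 1 and 2 contribute $O(\eta^2\rho^{3\delta}K^{-\sigma-3\mu/2})$ after summing over blocks.
* Type 3 obeys the same bound by Lemma 7(a), since $Ky_0=K^{1/4}$.
* The source $f$ on blocks $S\le K^{1-\theta}$ contributes $O(\eta K^{-\sigma-\theta/3})$, by (3.8).
* On middle blocks, $1_{y<y_0/2}f$ contributes $O(\eta K^{-1})$ by Lemma 7(a). So does $1_{y>y_0/2}f$, by the exponential weight, because $x\ge K^{1/5}/2$ there.

Hence
$$\mathcal D(\rho)\lesssim\eta\rho^{3\delta}K^{-\sigma-3\mu/2}+\eta^2\int^\rho\mathcal D(s)\,\frac{ds}s,$$
where the integral runs over middle blocks. For $\eta^2\ll\delta$, Gronwall's inequality gives $\mathcal D\lesssim\eta\rho^{3\delta}K^{-\sigma-3\mu/2}$. By (4.3), $1_{y>-y_0}g_+$ has type 1. ∎

We now finish the proof of (ii). Put
$$X=(\rho^{1/2}z,\ \partial_\rho(\rho^{1/2}z)),\qquad Z=X+\alpha h^{1/2}\mathcal B,\qquad\eta_2=[z]+\eta^2.$$
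Since $V-Z=U-X$, we have $\partial_\rho Z=\mathcal AZ+\mathcal N$, with no term linear in $f$. Also $\|\mathbf Z(\rho_0)\|_{H^1}\lesssim\eta_2$. As in §3.4, $\|\mathbf Z\|_B+\|\mathbf X\|_B\lesssim\eta_2\rho^\delta$.

From $\partial_x=\cosh y\,d-hx\,\partial_\rho$ and the equation for $z$,
$$\rho^{1/2}|\partial^{\le1}\partial_xz|\lesssim\langle x\rangle^2\big(|d\mathbf X|+h|\mathbf X|+h|n|\big).$$
Write $\|g\|_R=\|e^{-\nu|x|/2}g\|_{L^2_{\rho,y}(I_R\times\mathbb R)}$, so that
$$\|g\|_R\lesssim R^{-1/2}\sup_y\|g\|_{L^2(I_R)}.$$
The terms $h|\mathbf X|+h|n|$ have norm $O(\eta_2R^{-1+\delta})$. Since $t\le\rho\langle x\rangle$, it suffices to prove that on every block
$$\|d\mathbf Z\|_R+\|h^{1/2}d\boldsymbol{\mathcal B}\|_R\lesssim\eta_2R^{-\sigma-\mu/5}.\tag{4.4}$$

**Frequencies $K\le R^{1+\mu}$.** We claim that for every $K$-symbol $M$,
$$\sup_{|y|\le y_0/2}\|M\Pi Z^+\|_{L^2(I_R)}\lesssim c_{K,R}\,\eta_2R^{3\delta}K^{-\sigma-3\mu/2}.\tag{4.5}$$
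Use Duhamel's formula and Lemma 8. Lemma 7(b) and Minkowski's inequality handle the data, the $h^2$ term, type 1, and type 2 on earlier blocks. Lemma 7(a) and $c_{K,R}\ge R^{1/2}$ handle type 3.

For a type 2 function $g$ on $I_R$ itself, divide $I_R$ into about $K^\theta$ equal intervals $I$. On each $I$, split the Duhamel integral at the left endpoint of $I$. By Lemma 7(b), its $L^2(I)$ norm is at most a constant times
$$c_{K,R}\big(\Theta K^{-\theta}+(RK^{-\theta})^{1/2}\|g\|_{L^2(I)L^2}\big).$$
The square sum over $I$ is $O(c_{K,R}\Theta K^{-\theta/2})$. Since $\theta/2>3\mu/2$, this proves (4.5).

Where $|y|>y_0/2$ we have $|x|\ge R^{1/5}/2$, and the exponential weight makes the contribution negligible. Therefore
$$\|dP_K\mathbf Z\|_R\lesssim\eta_2R^{3\delta}\,R^{-\frac12}\,\frac KR\,c_{K,R}\,K^{-\frac12-\frac52\mu}\lesssim\eta_2R^{3\delta}R^{-\frac12-\frac54\mu}.$$
Indeed, the factor after $\eta_2R^{3\delta}$ is comparable to

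* $R^{-1}K^{1-5\mu/2}$ for $K\le R^{1/2}$,
* $R^{-1/2}K^{-5\mu/2}$ for $R^{1/2}\le K\le R$,
* $R^{-1}K^{1/2-5\mu/2}$ for $R\le K\le R^{1+\mu}$.

For $K=1$ the bound follows from Bernstein's inequality.

For the normal form term, (4.1) and the kernel bounds of §3.3 give
$$|dP_K\boldsymbol{\mathcal B}|\lesssim\min(1,K/R)\,\eta^2R^{2\delta}(|y|+K^{-1}+R^{-1})^{2\mu}\lesssim\eta^2R^{2\delta-2\mu}\langle x\rangle.$$
So $\|h^{1/2}dP_K\boldsymbol{\mathcal B}\|_R\lesssim\eta^2R^{-\sigma-\mu+2\delta}$. There are $O(\log R)$ frequencies in this range, so they satisfy (4.4).

**Frequencies $K>R^{1+\mu}$.** Here $|\xi E(\rho,\rho_0)|\lesssim R^{-3/2}|k|$. By Plancherel, the data contribute $O(\eta_2R^{-1})$ in total.

By (3.7), the sources in (3.2) for $P_KZ^\pm$ have $L^1([\rho_0,2R])L^2$ norm $O(\eta_2R^{1+\delta}K^{-1-\sigma})$. By Lemma 7(b), they contribute $O(\eta_2R^\delta K^{-\sigma})$ to $\|dP_K\mathbf Z\|_R$. By (3.6), $\|h^{1/2}dP_K\boldsymbol{\mathcal B}\|_R$ has the same bound. The sum over $K$ is $O(\eta_2R^{-\sigma-\mu/2+\delta})$.

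This proves (4.4) and Proposition 6. ∎

## 5. Proof of Theorem 1

### 5.1 Frames and modulation

Assume $\epsilon>0$, and let $\epsilon_1=C_1\epsilon$ with $C_1$ large. For $|\vartheta|\le\epsilon_1$, pass to the Lorentz frame of rapidity $\operatorname{artanh}v_0+\vartheta$. In this frame $\phi_0=H(x\cosh\vartheta+t\sinh\vartheta)$.

The set $\{t^2-x^2\le4\}$ is Lorentz invariant and lies in $\{|x|\ge|t|-2\}$. So Lemma 4 gives
$$|\Gamma^{\le4}(\phi-H)|+\langle t,x\rangle|\Gamma^{\le2}(\phi-H)|\lesssim\epsilon_1\quad\text{in }\mathcal O.\tag{5.1}$$

Write $H_a=H(\cdot-a)$. While $\|\phi(t)-H\|_\infty<c_0$, for a small fixed $c_0$, the implicit function theorem gives a small $a(t)\in C^3$ with
$$\phi=H_a+u,\qquad\langle u,H_a'\rangle=0 .$$
The equation for $u$ is
$$\Box u+W'(H_a+u)-W'(H_a)=\ddot aH_a'-\dot a^2H_a''.\tag{5.2}$$
Differentiating the orthogonality condition once at $t=0$ gives
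$$\dot a(0)=-\vartheta+O(\epsilon+\epsilon_1^2),\qquad a(0)=O(\epsilon_1).\tag{5.3}$$
Differentiating it twice and using (5.2) gives
$$\begin{aligned}\ddot a\big(\|H'\|_2^2-\langle u,H_a''\rangle\big)={}&2\dot a\langle u_t,H_a''\rangle-\dot a^2\langle u,H_a'''\rangle\\&+\langle W'(H_a+u)-W'(H_a)-W''(H_a)u,\ H_a'\rangle.\end{aligned}\tag{5.4}$$

### 5.2 The a priori estimate

Let $\mathcal M(T)=\|u\|_{LE^2(D_T)}+\|u\|_{L^\infty(D_T)}$.

**Proposition 9.** There are $C_2,\eta_0>0$ such that the following holds for $T\ge2$ and $\epsilon_1\le\eta\le\eta_0$. If $a$ is defined on $[0,T]$, $|\dot a|\le\eta\langle t\rangle^{-2\sigma}$ there, and $\mathcal M(T)\le\eta$, then
$$\int_0^T\langle t\rangle^{2\sigma}|\ddot a|\,dt\le C_2\eta^2,\qquad\mathcal M(T)\le C_2(\epsilon_1+\eta^2).$$

*Proof.* Put $\epsilon_2=\epsilon_1+\eta^2$. Space-time norms are over $D_T$ unless indicated.

*Step 1: the center.* Since $2\sigma>1$, we have $|a|\lesssim\eta$. Let $\mathfrak u_j=\|e^{-\nu|x|}\partial^{\le j}u(t)\|_2$. Sobolev's inequality in $t$ gives $\mathfrak u_1\lesssim\eta$. From (5.4) and its derivative,
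$$|\ddot a|\lesssim(|\dot a|+\mathfrak u_1)\mathfrak u_1,\qquad|\dddot a|\lesssim\eta\,\mathfrak u_2 .$$
This proves the first assertion. It also shows that the right side of (5.2) is $O(\eta^2)$ in $Y$, and that $|a|+|\dot a|\lesssim\epsilon_2\langle t\rangle$.

*Step 2: the two sides of the kink.* Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Put
$$g=\big(1-\chi(t-\langle x\rangle-1)\big)(H_a-H),\qquad\tilde u=u+g.$$
Then $\tilde u=\phi-H$ in $\mathcal O$. Since $|x|\ge t-4$ on the support of $g$, Step 1 gives
$$|\partial^{\le1}g|\lesssim\epsilon_2e^{-|x|/2-t/4},\qquad\|\partial^{\le2}g\|_Y\lesssim\epsilon_2.$$
Hence
$$\Box\tilde u+W'(H_a+\tilde u)-W'(H_a)=F_0,\qquad\|F_0\|_Y\lesssim\epsilon_2 .$$

Let $\chi_\pm=\chi(\pm x)$ and $u_\pm=\chi_\pm\tilde u$. Let $N_\pm\in C_c^\infty$ equal $W'(\zeta_\pm+s)-m_\pm^2s$ for $|s|\le1$. Then $(\Box+m_\pm^2)u_\pm+N_\pm(u_\pm)=F_\pm$, where
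$$\begin{aligned}F_\pm={}&\chi_\pm F_0-2\chi_\pm'\tilde u_x-\chi_\pm''\tilde u+N_\pm(\chi_\pm\tilde u)-\chi_\pm N_\pm(\tilde u)\\&-\chi_\pm\big[W'(H_a+\tilde u)-W'(H_a)-W'(\zeta_\pm+\tilde u)\big].\end{aligned}$$
Apart from $\chi_\pm F_0$, this expression is $O(e^{-|x|}|\partial^{\le1}\tilde u|)$, and its first derivatives are $O(e^{-|x|}|\partial^{\le2}\tilde u|)$. So
$$\|F_\pm\|_Y\lesssim\epsilon_2+\|u\|_{LE^2}\lesssim\eta.\tag{5.5}$$
In $\mathcal O$ the formula for $F_\pm$ holds with $a=0$ and $F_0=0$, so $|\partial^{\le1}F_\pm|\lesssim\epsilon_1e^{-|x|}$ there.

Extend $F_\pm$ past $t=T$ by even reflection in time and a cutoff to $t\le T+1$. Both bounds persist. Next, $\partial_y=\Gamma_0$ and $\rho\partial_\rho=\pm\Gamma_0+(t\mp x)(\partial_t\mp\partial_x)$, so (5.1) gives $[\chi_\pm(\phi-H)]\lesssim\epsilon_1$.

Solve the equation for $u_\pm$ in all of $\mathcal I$ with these data and the extended source. By finite speed of propagation the solution equals $u_\pm$ for $t\le T$. Thus Proposition 6 applies, with $C\eta$ in place of $\eta$.

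*Step 3: odd reflection.* Let $\psi=\chi(\rho)$ in the forward cone and $\psi=0$ elsewhere. Let $\Lambda_\pm$ be the retarded solution of $(\Box+m_\pm^2)\Lambda_\pm=\psi F_\pm$. It vanishes outside $\{\rho\ge1\}$. The weighted energy inequality on $1\le\rho\le2$ gives $[\Lambda_\pm]+\|\Lambda_\pm\|_{LE^2(\mathcal O)}\lesssim\epsilon_1$.

The function $z_\pm=u_\pm-\Lambda_\pm$ solves
$$(\Box+m_\pm^2)z_\pm=-N_\pm(u_\pm)+(1-\psi)F_\pm.\tag{5.6}$$
Proposition 6(ii) in $\mathcal I$, and (5.1) in $\mathcal O$, give $\|\partial_xz_\pm\|_{LE^1}\lesssim\epsilon_2$. Define
$$z^o_\pm(t,x)=z_\pm(t,x)-z_\pm(t,-x)=\int_{-x}^x\partial_xz_\pm(t,x')\,dx' .$$
Young's convolution inequality controls $z_\pm^o$ and $\partial_tz^o_\pm$ in the weighted norm. The odd part of (5.6) controls $\partial_t^2z^o_\pm$. Hence
$$\|z^o_\pm\|_{LE^2}\lesssim\epsilon_2.\tag{5.7}$$
The right side of (5.6) is supported in $\pm x\ge1$. So $z_\pm^o$ also solves (5.6) on $\pm x>0$.

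*Step 4: gluing.* Let $r=\tilde u-\sum_\pm\chi_\pm z^o_\pm$. Then
$$\begin{aligned}(\partial_t^2+L)r={}&F_0-\Big[W'(H_a+\tilde u)-W'(H_a)-W''(H)\tilde u-\sum_\pm\chi_\pm N_\pm(\chi_\pm\tilde u)\Big]\\&-\sum_\pm\Big[\chi_\pm(1-\psi)F_\pm+\chi_\pm(W''(H)-m_\pm^2)z^o_\pm-2\chi_\pm'\partial_xz^o_\pm-\chi_\pm''z^o_\pm\Big].\end{aligned}$$
In the first bracket the far-field nonlinearities cancel. By Taylor's formula, this bracket and its first derivatives are
$$O\big(e^{-|x|}(|a|+|\dot a|+|\tilde u|)\,|\partial^{\le1}\tilde u|\big).$$
Together with (5.7), this shows that the whole right side is $O(\epsilon_2)$ in $Y$.

For $t\le1$ we have $r=(1-\chi_+^2-\chi_-^2)(\phi-H)$, which has compact support and is $O(\epsilon_1)$ in $C^2$. Lemma 5 applied to $\chi(2t)r$ therefore gives $\|P_cr\|_{LE^2}\lesssim\epsilon_2$. By (5.7) and the bounds on $g$, we get $\|P_cu\|_{LE^2}\lesssim\epsilon_2$.

Also $\langle u,H'\rangle=\langle u,H'-H_a'\rangle$, so $\|(1-P_c)u\|_{LE^2}\lesssim\eta^2$. Thus $\|u\|_{LE^2}\lesssim\epsilon_2$.

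Now (5.5) improves to $\|F_\pm\|_Y\lesssim\epsilon_2$, and Proposition 6(i) with (5.1) gives $|u_\pm|\lesssim\epsilon_2$. For $|x|\le2$, the two-dimensional embedding $H^2\subset L^\infty$ gives $|u|\lesssim\epsilon_2$. ∎

### 5.3 Choice of the final frame

Take $\eta=C_3\epsilon_1$ with $C_3$ large, and then take $\epsilon$ small. Since $D_2\subset\mathcal O$, the hypotheses of Proposition 9 hold strictly for $T=2$.

Let $T_\vartheta$ be the supremum of those $T$ for which $\|\phi-H\|_\infty<c_0$ and $|\dot a|<\eta\langle t\rangle^{-2\sigma}$ on $[0,T]$. By Proposition 9 and continuity, $\mathcal M(T)\le\eta/2$ for all $T<T_\vartheta$. Consequently $\|\phi-H\|_\infty\lesssim\eta$ on $[0,T_\vartheta)$, and
$$|\dot a(t')-\dot a(t)|\le C_2\eta^2\langle t\rangle^{-2\sigma}\qquad(t\le t'<T_\vartheta).\tag{5.8}$$
Define
$$\Sigma_\pm=\{\vartheta\in[-\epsilon_1,\epsilon_1]:\ \pm\dot a(t)>2C_2\eta^2\langle t\rangle^{-2\sigma}\text{ for some }t<T_\vartheta\}.$$
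These sets are relatively open, because $\phi$ depends continuously on $\vartheta$ in $C^1(D_T)$. That continuity follows from (5.1) and the boundedness of $D_T\setminus\mathcal O$. The sets are disjoint by (5.8). By (5.3), $\mp\epsilon_1\in\Sigma_\pm$ when $C_1$ is large.

By connectedness, some $\vartheta$ lies in neither set. For this $\vartheta$,
$$|\dot a|\le2C_2\eta^2\langle t\rangle^{-2\sigma}\quad\text{on }[0,T_\vartheta),$$
which forces $T_\vartheta=\infty$. In particular $a(t)=a_\infty+O(\epsilon^2\langle t\rangle^{-2\mu})$, with $a_\infty=O(\epsilon)$.

### 5.4 Asymptotics

Denote the coordinates of this frame by $(t',x')$ and its velocity by $v_+$. In this frame
$$\phi=H(x'-a(t'))+u_++u_-+u_{\rm mid},\qquad u_{\rm mid}=(1-\chi_+-\chi_-)\tilde u-g .$$
Proposition 6(i) applies globally to $u_\pm$, with $\alpha=W'''(\zeta_\pm)/2$ and $\beta=W''''(\zeta_\pm)/6$. These values give $\kappa=\kappa_\pm$. Each amplitude vanishes on the opposite half-line, because $u_\pm$ does.

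Returning to the original frame fixes $\rho$ and translates $y$ by $y_+$. Let $A$ be the sum of the two translated amplitudes, and put
$$q(t)=v_+t+a(t/\gamma_{v_+})/\gamma_{v_+},\qquad x_+=a_\infty/\gamma_{v_+}.$$
The stated bounds on $v_+$, $x_+$, $q$ and $A$ follow. Now fix a time $t\ge1$ in the original frame.

**The part of the slice in $\mathcal I$.** Here $t'\approx t$ and $t'=t/\gamma_{v_+}-v_+x'$. So $H(x'-a(t'))$ differs from $H(\gamma_{v_+}(x-q(t)))$ by $O(\epsilon^2t^{-1})$ uniformly. It differs from $\phi_+$ by $O(\epsilon^2t^{-2\mu})$ in the energy norm.

The term $u_{\rm mid}$ is $O(\epsilon t^{-\sigma})$ in both norms. This follows from the $LE^2$ bound, the Sobolev and trace theorems, and the bound on $g$.

The errors in Proposition 6(i) are $O(\epsilon\rho^{-1/2-c}e^{-3|y|/4})$ with $c=\mu/5$. Since $\rho=t/\cosh y$, they are $O(\epsilon t^{-1/2-c})$. Cartesian derivatives cost a factor $\cosh y$, and $dx=t\,dy/\cosh^2y$. Their squared energy norm is therefore at most
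$$C\epsilon^2t^{-2c}\int(\cosh y)^{1+2c}e^{-3|y|/2}\,dy\lesssim\epsilon^2t^{-2c}.$$

**The rest of the slice.** Lemma 4 gives $|\partial^{\le1}(\phi-\phi_0)|\lesssim\epsilon/\langle t,x\rangle$. The three kinks $\phi_0$, $\phi_+$ and $H(\gamma_{v_+}(x-q))$ differ by $O(\epsilon e^{-c'\langle t,x\rangle})$, together with their first derivatives. On the support of $\Psi$ here we have $\cosh y\ge t/2$. So $\Psi$ contributes $O(\epsilon t^{-3/4})$ to (a) and $O(\epsilon t^{-1/4})$ to (b).

This proves (a) and (b).

**Proof of (c).** Let $v=v_+$. Conservation of energy and momentum shows that
$$\begin{aligned}&\int\Big(\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi)+v\phi_t\phi_x\Big)dx-\gamma_v^{-1}\int_{\zeta_-}^{\zeta_+}\sqrt{2W}\\&\qquad=\frac12\int\Big[(\phi_t+v\phi_x)^2+\big(\gamma_v^{-1}\phi_x-\sqrt{2W(\phi)}\big)^2\Big]dx\end{aligned}$$
is constant in time; the equality is Bogomolny's identity. This quantity vanishes for $\phi_+$. If $A\equiv0$, then by (b) it vanishes for $\phi$ too, so $\phi_t+v\phi_x=0$. Then $\|\phi-\phi_+\|_{L^2}$ is constant and tends to zero. ∎

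## 6. Proofs of the corollaries

**Corollary 2.** By stationary phase and density, finite-energy free waves correspond bijectively to amplitudes $A_*\in L^2(\cosh y\,dy)$. The wave is asymptotic to $\rho^{-1/2}A_*e^{im\rho}$ in the sense of (b), with error $o(1)$.

If $\kappa A\equiv0$, take $A_*=A$. Conversely, free scattering and (b) force $Ae^{i\kappa|A|^2\log(t/\cosh y)}$ to converge in $L^2_{\rm loc}(dy)$. Comparing times $t$ and $2t$, and using that $A$ is small, gives $\kappa A\equiv0$.

Flatness of order 5 gives $\kappa_\pm=0$. The last assertion follows from (c). ∎

**Corollary 3.** We use the factorization in [KMMV]. With $D=\partial_x-H''/H'$,
$$L=D^*D,\qquad DD^*=-\partial_x^2+P,\qquad P=\big((W')^2/W-W''\big)(H).$$
Suppose that $P\ge\min m_\pm^2$ and that $P$ is not constant. Let $f$ be a real bounded solution of $Lf=\lambda f$ with $0<\lambda\le\min m_\pm^2$. Then $g=Df$ is bounded and $g''=(P-\lambda)g$. Hence
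$$(g^2)''=2(g')^2+2(P-\lambda)g^2\ge0 .$$
A bounded convex function on $\mathbb R$ is constant, so $g=0$. Then $\lambda f=D^*g=0$, and (S) holds.

For $\phi^6$ one computes $P=1+3H^4$. Under the criterion of [KMMV], $P$ is nonconstant and $P\ge\min m_\pm^2$ by [KMMV, §2.1]. ∎
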